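# The strong colouring conjecture holds asymptotically, and exactly when 2Δ+1 is a prime power

Claude

*Autonomous unpublished manuscript*

**Abstract.** The strong colouring conjecture says that if the vertices of a graph of maximum degree Δ are split into blocks of size 2Δ, then some proper 2Δ-colouring uses every colour once in every block. We prove the conjecture, in list-colouring form, whenever 2Δ+1 is a prime power. This includes the first open case Δ = 2, the "cycles plus K₄'s" problem. For all Δ, the strong chromatic number is at most 2Δ + O(Δ^0.525). The leading constant is optimal, and improves Haxell's constant 11/4. We deduce the asymptotically optimal form of the partition-equitability theorem of Barman and Viswanathan, and a better bound for equitable colourings of weighted graphs. The method also proves Engström's conjecture on Tverberg graphs for all prime powers, with the optimal constant.

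## 1. Introduction

A graph $G$ is *strongly $k$-colourable* if, for every partition of its vertices into blocks of size at most $k$, it has a proper $k$-colouring that is injective on each block. The least such $k$ is the *strong chromatic number* $\chi_s(G)$, introduced by Alon [2] and Fellows [13]. Conventions about blocks smaller than $k$ vary. They do not affect bounds in terms of the maximum degree $\Delta$, since blocks can be padded with isolated vertices.

**Strong colouring conjecture** (folklore; stated in [1]). *If $G$ has maximum degree $\Delta\ge1$, then $\chi_s(G)\le 2\Delta$.*

The bound would be tight: take $K_{\Delta,\Delta}$ with its two sides as blocks.

This problem underlies the work of Barman and Viswanathan [7] on weighted versions of the Hajnal–Szemerédi theorem. Their main tool shows that $(4t+2)\Delta$ colours suffice to split each of $t$ given disjoint vertex sets evenly among the colour classes. The best such bound that is independent of $t$ is exactly the worst-case strong chromatic number.

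They also asked whether $O(\Delta)$ colours suffice for an *EQ1 colouring* under nonnegative vertex weights. This is a proper colouring in which each nonempty class, after its heaviest vertex is removed, weighs no more than any other class.

### Previous results

- Alon [2] proved $\chi_s=O(\Delta)$. The best general bounds are Haxell's: $\chi_s\le3\Delta-1$ [16] and $\chi_s\le(11/4+o(1))\Delta$ [17].
- Aharoni, Berger and Ziv [1] proved the fractional version of the conjecture.
- For $n$-vertex graphs, the conjecture holds when $\Delta\ge n/6$ (Axenovich and Martin [5]). It holds asymptotically when $\Delta=\Omega(n)$ (Lo and Sanhueza-Matamala [21]).
- Better bounds are known when every vertex has few neighbours in each block (Loh and Sudakov [22], Zhang [25]).
- The conjecture was open for every $\Delta\ge2$. For $\Delta=2$, see the partial results in [23, 10] and Haxell's recent statement of the problem [18].
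- Haviv [19] answered the EQ1 question by deducing from Haxell's theorem that $3\Delta-1$ colours suffice.

### New results

Put
$$\theta(G)=\max_{H\subseteq G}\ \min_{uv\in E(H)}\big(d_H(u)+d_H(v)\big),$$
where $H$ ranges over subgraphs with at least one edge. Put $\theta(G)=0$ if $G$ has no edges. Then $\theta(G)\le2\Delta$, and $\theta(G)\le\Delta+t$ if $G$ is $t$-degenerate.

Given a partition of $V(G)$ into blocks of size exactly $k$, let $G^+$ be obtained from $G$ by making every block a clique.

**Theorem A.** *If $k+1$ is a prime power and $\theta(G)\le k$, then $G^+$ is $k$-choosable.*

The hypothesis cannot be relaxed to $\theta(G)\le k+1$. Take $K_{a,b}$ with $a+b=k+1$, and put each side in its own padded block.

**Theorem B.** *If there is a prime $p$ with $k<p\le 2k+1-\theta(G)$, then $G^+$ is $k$-choosable.*

Theorem B contains the prime case of Theorem A and has a short elementary proof. It alone gives the case $\Delta=2$ and the asymptotic form of the conjecture.

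Let $q(\Delta)$ be the least prime power greater than $2\Delta$.

**Corollary C.** *Let $G$ have maximum degree at most $\Delta$, where $\Delta\geq1$. Then $G$ is strongly $k$-colourable for every $k\ge q(\Delta)-1$. In particular:*

1. *$\chi_s(G)\le2\Delta$ whenever $2\Delta+1$ is a prime power. This covers every $\Delta\le15$ except $7$ and $10$.*
2. *$\chi_s(G)\le2\Delta+O(\Delta^{0.525})$ for all $\Delta$.*

**Corollary D.** *Let $G$ have maximum degree at most $\Delta$, and let $k\ge q(\Delta)-1$.*

1. *For every partition $V_1,\dots,V_t$ of $V(G)$, there is a proper $k$-colouring in which each class has $\lfloor |V_j|/k\rfloor$ or $\lceil |V_j|/k\rceil$ vertices of each $V_j$. For every $k<2\Delta$ this statement is false for some $G$.*
2. *For all nonnegative vertex weights, $G$ has an EQ1 $k$-colouring.*

The proof of Theorem A also yields a Tverberg theorem with constraints.

**Theorem E.** *Let $q$ be a prime power, and let $G$ be a graph on $(d+1)(q-1)+1$ vertices with $\theta(G)<q$. (It suffices that $q>2\Delta$.) Let $f$ be a continuous map from the simplex on $V(G)$ to $\mathbb R^d$. Then $V(G)$ can be partitioned into $q$ independent sets such that the images of the $q$ faces they span have a common point.*

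Engström [11] proved this conclusion for $q>\Delta(\Delta+1)$. He conjectured that $q>K\Delta$ suffices for some constant $K$. Engström and Norén [12] proved a version that uses a factor $1+\varepsilon$ more vertices. Theorem E gives $K=2$ for all prime powers $q$, and this is best possible.

We do not prove the exact bound $2\Delta$ when $2\Delta+1$ is not a prime power. Our proofs give no polynomial-time algorithm. The EQ1 threshold remains between about $3\Delta/2$ [7] and $(2+o(1))\Delta$.

### Method and credit

We use the Alon–Tarsi polynomial method [3, 4], as Fleischner and Stiebitz did for the cycle-plus-triangles theorem [14]. Our key step is an induction on edges in characteristic $p$, modulo the image of $\sum_v\partial/\partial x_v$.

The special role of size $p-1$ appears earlier in Glynn's theorem on Latin squares [15] and in the coloured Tverberg theorem of Blagojević, Matschke and Ziegler [9]. Lemma 2 is an explicit instance of the classical decomposition of a tensor product of Jordan blocks. Tensoring with a Steinberg module in Section 4 is a device from the theory of higher Verlinde categories, due to Benson, Etingof and Ostrik [8] and to Coulembier. Proposition 8 adapts the Borsuk–Ulam arguments of Dold, Özaydin and Volovikov [24].

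## 2. Set-up

Write $V=V(G)$ and $n=|V|$. We order the edges $e_1,\dots,e_\ell$ from last to first, each time removing an edge whose degree sum in the remaining graph is least. Let $G_j=(V,\{e_1,\dots,e_j\})$. Then
$$d_{G_j}(u)+d_{G_j}(v)\le\theta(G)\qquad\text{whenever } e_j=uv. \tag{1}$$
Taking $H$ to be a star shows that every non-isolated vertex has degree at most $\theta(G)-1$.

Fix a field. Let $N_a$ be the space of polynomials of degree at most $a$ in one variable. We identify $\bigotimes_{v\in V}N_{a_v}$ with the polynomials in $(x_v)_{v\in V}$ of degree at most $a_v$ in each $x_v$. Fix an order on $V$ and put
$$P_G=\prod_{uv\in E(G),\ u<v}(x_u-x_v).$$

Suppose $V$ is partitioned into blocks $B_1,\dots,B_m$ of size $k$, and is ordered block by block. Define a linear functional on $N_{k-1}^{\otimes k}$ by sending $f_1\otimes\dots\otimes f_k$ to the determinant of $(f_1,\dots,f_k)$ in the basis $1,x,\dots,x^{k-1}$. Let $F$ be the tensor product of these functionals over the $m$ blocks. It is a functional on $N_{k-1}^{\otimes n}$.

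Thus $F$ vanishes on a monomial unless the exponents in each block are a permutation of $0,\dots,k-1$. In that case its value is the product of the signs of these permutations. Put
$$\Phi=\prod_{i=1}^m\ \prod_{u<v\text{ in }B_i}(x_v-x_u).$$
Expanding the Vandermonde determinants gives, for $f\in N_{k-1}^{\otimes n}$,
$$F(\Phi)=(k!)^m,\qquad F(f)=\pm\Big[\prod_v x_v^{k-1}\Big](f\Phi), \tag{2}$$
where the brackets extract a coefficient.

**Lemma 1.** *Suppose that, over some field, $F(P_GQ)\ne0$ for some $Q\in\bigotimes_vN_{k-1-d_G(v)}$. Then $G^+$ is $k$-choosable.*

*Proof.* By (2), some monomial with all exponents at most $k-1$ has nonzero coefficient in $P_G\Phi$ over that field. Hence it has nonzero coefficient over $\mathbb Z$. The polynomial $P_G\Phi$ is homogeneous, so this monomial has maximum total degree.

By the Combinatorial Nullstellensatz [3], $P_G\Phi$ does not vanish identically on any product of $k$-element subsets of $\mathbb Q$. Name the colours by rational numbers. A point in the product of the lists where $P_G\Phi\neq0$ is a proper list colouring of $G^+$. ∎

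## 3. Proof of Theorem B

Work over $\mathbb F_p$, and let $D=\sum_v\partial/\partial x_v$. This derivation kills every difference $x_u-x_v$, and it preserves every space $\bigotimes_vN_{a_v}$. Moreover,
$$F(Df)=0\qquad\text{for all } f\in N_{k-1}^{\otimes n}. \tag{3}$$
Indeed, $\sum_i\det(f_1,\dots,f_i',\dots,f_k)$ equals $\det(f_1,\dots,f_k)$ times the trace of $d/dx$ on $N_{k-1}$, and this trace is zero.

**Lemma 2.** *Let $0\le a,b\le p-2$ with $a+b\ge p-1$, and put $c=a+b-p+2\ge1$. Let $M=N_a\otimes N_b$, in variables $x,y$, and let $\delta=\partial_x+\partial_y$. There is a decomposition into $\delta$-invariant subspaces*
$$M=M_0\oplus\dots\oplus M_{c-1}\oplus M',\qquad M'=(x-y)^c\,(N_{a-c}\otimes N_{b-c}),$$
*where each $M_j$ has a basis of the form $g_j,\delta g_j,\dots,\delta^{p-1}g_j$.*

*Proof.* Both $a-c=p-2-b$ and $b-c=p-2-a$ are nonnegative. The space $M'$ is $\delta$-invariant, and $\delta^p=\partial_x^p+\partial_y^p=0$.

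For $0\le j<c$ we have $p-1+j\le a+b$. So we may choose a monomial $g_j=x^\alpha y^\beta\in M$ of degree $p-1+j$. Consider
$$h_j=\delta^{p-1}g_j=\sum_{i=0}^{p-1}\binom{p-1}{i}\,\partial_x^i\,\partial_y^{p-1-i}\,x^\alpha y^\beta .$$
Different $i$ give different monomials. The term $i=\alpha$ is nonzero, because $\alpha,\beta<p$ and $p-1-\alpha\le\beta$. Thus $h_j$ is nonzero and homogeneous of degree $j$.

We claim that the $cp$ polynomials $\delta^ig_j$ $(0\le i<p,\ 0\le j<c)$ are linearly independent modulo $M'$. Suppose a nontrivial combination lies in $M'$, and let $i_0$ be the least $i$ that occurs in it. Applying $\delta^{p-1-i_0}$ shows that a nontrivial combination of $h_0,\dots,h_{c-1}$ lies in $M'$. This is a nonzero polynomial of degree less than $c$ that is divisible by $(x-y)^c$, which is impossible.

Finally,
$$cp+\dim M'=(a+b+2-p)p+(p-1-a)(p-1-b)=(a+1)(b+1)=\dim M.\qquad∎$$

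**Lemma 3.** *Let $X=\bigotimes_wN_{a_w}$. Let $u\neq v$ satisfy $a_u,a_v\le p-2$ and $a_u+a_v\ge p-1$. Let $X'$ be obtained from $X$ by lowering $a_u$ and $a_v$ by one. Every $Q\in X$ with $DQ=0$ can be written as*
$$Q=(x_u-x_v)Q'+DR,\qquad Q'\in X',\quad DQ'=0,\quad R\in X.$$

*Proof.* Write $X=M\otimes U$ and $D=\delta+D'$. Here $M$ and $\delta$ involve $x_u,x_v$, while $U$ and $D'$ involve the other variables. By Lemma 2, $X$ is the direct sum of the $D$-invariant spaces $M'\otimes U$ and $M_j\otimes U$. So $D$ kills each component of $Q$.

The component in $M'\otimes U$ equals $(x_u-x_v)Q'$ for some $Q'\in X'$. Since $(x_u-x_v)DQ'=0$, we have $DQ'=0$.

Write the component in $M_j\otimes U$ as $\sum_{i=0}^{p-1}(\delta^ig_j)\,r_i$ with $r_i\in U$. Applying $D$ and comparing coefficients of $\delta^ig_j$ gives $r_{i-1}=-D'r_i$ for $1\le i\le p-1$. Since $\binom{p-1}{i}\equiv(-1)^{p-1-i}\pmod p$, the component equals
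$$\sum_{i=0}^{p-1}(\delta^ig_j)\,(-D')^{p-1-i}r_{p-1}=D^{p-1}(g_j\,r_{p-1}).$$
This lies in $DX$. ∎

*Proof of Theorem B.* For $j=0,\dots,\ell$ we construct a polynomial $Q_j$ such that
$$Q_j\in\bigotimes_vN_{k-1-d_{G_j}(v)},\qquad DQ_j=0,\qquad F(P_{G_j}Q_j)=(k!)^m.$$
By (2) we may take $Q_0=\Phi$.

Suppose $Q_{j-1}$ is given, and let $e_j=uv$ with $u<v$. The degree bounds for $Q_{j-1}$ at $u$ and $v$ are $a_u=k-d_{G_j}(u)$ and $a_v=k-d_{G_j}(v)$. Both are at most $k-1\le p-2$. By (1),
$$a_u+a_v\ge2k-\theta(G)\ge p-1.$$
Lemma 3 gives $Q_{j-1}=(x_u-x_v)Q_j+DR$, where $Q_j$ has the required degrees and $DQ_j=0$. Multiply by $P_{G_{j-1}}$, which $D$ kills:
$$P_{G_{j-1}}Q_{j-1}=P_{G_j}Q_j+D(P_{G_{j-1}}R).$$
The polynomial $P_{G_{j-1}}R$ lies in $N_{k-1}^{\otimes n}$. So (3) gives $F(P_{G_j}Q_j)=F(P_{G_{j-1}}Q_{j-1})$, which completes the induction.

Since $k<p$, we obtain $F(P_GQ_\ell)=(k!)^m\ne0$. Lemma 1 finishes the proof. ∎

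## 4. Prime powers

Throughout this section $q=p^r$, and $G$ is a graph with $n\geq1$ vertices and $\theta(G)\le q-1$. All degrees are therefore at most $q-2$. When $r>1$, the number $(q-1)!$ vanishes modulo $p$, so we need a different argument.

Work over $\mathbb K=\overline{\mathbb F}_p$. The group $A=(\mathbb F_q,+)$ acts on polynomials, with $t\in A$ subtracting $t$ from every variable. This action fixes $P_G$. A *module* is a finite-dimensional $\mathbb KA$-module, and maps between modules are $A$-equivariant.

We use two standard facts.

- Since $A$ is a $p$-group, free, projective and injective modules are the same.
- If $A'\le A$, then $(\operatorname{Ind}_{A'}^AX)\otimes Y\cong\operatorname{Ind}_{A'}^A(X\otimes Y)$, and this module is free whenever $Y$ is free over $A'$. In particular, a free module tensored with any module is free.

Put
$$s=q/p,\qquad S=N_{s-1},\qquad T=S^*.$$

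### 4.1 Three lemmas on modules

**Lemma 4.** *The module $T$ is free over every proper subgroup of $A$.*

*Proof.* Every proper subgroup lies in a subgroup $A'$ of order $s$. Evaluation at the points of $A'$ identifies $S$ with the regular representation of $A'$. Duals and restrictions of free modules are free. ∎

**Lemma 5.** *Let $a,b\ge1$ and $a+b\le q-1$. The map*
$$N_{a-1}\otimes N_{b-1}\otimes S\longrightarrow N_a\otimes N_b\otimes S,\qquad f(x,y)\otimes z\mapsto(x-y)f(x,y)\otimes z,$$
*has an equivariant left inverse.*

*Proof.* Regard $N_e$ as the binary forms of degree $e$. This is a rational representation of $SL_2(\mathbb K)$, on which $A$ acts by unipotent matrices. There is an exact sequence of $SL_2$-representations
$$0\to N_{a-1}\otimes N_{b-1}\otimes S\to N_a\otimes N_b\otimes S\to N_{a+b}\otimes S\to0, \tag{4}$$
in which the surjection sets $y=x$. We show that it splits.

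A *good filtration* is a filtration whose quotients have the form $N_e$. We use the following results from Jantzen's book [20].

- **(i)** A tensor product of representations with good filtrations has a good filtration (II.4.21).
- **(ii)** If $X^*$ and $Y$ have good filtrations, then $\operatorname{Ext}^1_{SL_2}(X,Y)=0$ (II.4.13).
- **(iii)** If all weights of $X$ are at least $-e$, then $X\otimes N_e$ has a good filtration. This follows from the tensor identity and Kempf's vanishing theorem (I.3.6, II.4.5), by filtering $X$ as a representation of the Borel subgroup.
- **(iv)** The Steinberg module $S$ is self-dual (II.3.18). If $\lambda=\mu+js$ with $0\le\mu<s$ and $0\le j<p$, then the simple representation of highest weight $\lambda$ is $L(\lambda)\cong L(\mu)\otimes N_j^{(s)}$ (II.3.17). Here $N_j^{(s)}=\langle1,x^s,\dots,x^{js}\rangle\subseteq N_{js}$ is a Frobenius twist of $N_j$.

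By (i), the left term of (4) has a good filtration. By (ii) and the self-duality of $S$, it remains to show that $N_{a+b}^*\otimes S$ has one.

Every composition factor of $N_{a+b}^*$ is some $L(\lambda)$ with $\lambda\le q-1$. Write $\lambda=\mu+js$ as in (iv). Multiplication of polynomials is an isomorphism $N_j^{(s)}\otimes S\to N_{js+s-1}$. Therefore
$$L(\lambda)\otimes S\cong L(\mu)\otimes N_{js+s-1}.$$
The weights of $L(\mu)$ are at least $-(s-1)$, so (iii) gives a good filtration of $L(\lambda)\otimes S$. Combining these filtrations gives one of $N_{a+b}^*\otimes S$. ∎

Let $\mathcal R$ be the module of all functions $\mathbb F_q\to\mathbb K$. It is free of rank one, and evaluation embeds $N_a$ in $\mathcal R$ for $a\le q-1$. Put $W=N_{q-2}$. Since $\sum_{c\in\mathbb F_q}c^j=0$ for $0\le j\le q-2$, the space $W$ consists exactly of the functions with sum zero.

**Lemma 6.** *Let $0\le a\le q-2$. The map $f\mapsto(g\mapsto fg)$ embeds $N_{q-2-a}$ in $\operatorname{Hom}_{\mathbb K}(N_a,W)$ as a direct summand with a free complement.*

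*Proof.* The same formula, with pointwise multiplication, defines an injection $\iota:\mathcal R\to\operatorname{Hom}(N_a,\mathcal R)$. Both modules are free, so its cokernel is free.

Composing with summation over $\mathbb F_q$ gives a map $\pi:\operatorname{Hom}(N_a,\mathcal R)\to N_a^*$ with kernel $\operatorname{Hom}(N_a,W)$. The map $\pi\iota$ is onto, because the pairing $\sum_cf(c)g(c)$ on $\mathcal R$ is nondegenerate. Its kernel has dimension $q-1-a$ and contains $N_{q-2-a}$, so it equals $N_{q-2-a}$. Hence
$$\operatorname{Hom}(N_a,W)/\iota(N_{q-2-a})\cong\operatorname{Hom}(N_a,\mathcal R)/\iota(\mathcal R).$$
This quotient is free, so it splits off. ∎

### 4.2 The graph polynomial does not factor through a free module

Put $Z=\bigotimes_vN_{q-2-d_G(v)}$ and $\mathcal W=W^{\otimes n}$.

**Proposition 7.** *The map*
$$\beta:Z\otimes T\to\mathcal W\otimes T,\qquad Q\otimes t\mapsto P_GQ\otimes t,$$
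*does not factor through a free module.*

*Proof.* Let $X=\bigotimes_vN_{d_G(v)}$. The map $S\to X\otimes S$ given by $z\mapsto P_G\otimes z$ is the composite of the multiplications by the factors for $e_1,\dots,e_\ell$. By (1) and Lemma 5, each of these has a left inverse. So the composite has one.

Dualize and tensor with $\mathcal W$. We find that evaluation at $P_G$,
$$\mathrm{ev}:\operatorname{Hom}(X,\mathcal W)\otimes T\to\mathcal W\otimes T,$$
has a right inverse.

Now $\operatorname{Hom}(X,\mathcal W)=\bigotimes_v\operatorname{Hom}(N_{d_G(v)},W)$. By Lemma 6, the domain of $\mathrm{ev}$ is the direct sum of $Z\otimes T$ and a free module. The restriction of $\mathrm{ev}$ to $Z\otimes T$ is $\beta$.

Suppose $\beta$ factors through a free module. Then so does $\mathrm{ev}$, and hence so does the identity of $\mathcal W\otimes T$. This makes $\mathcal W\otimes T$ projective, and therefore free. But its dimension $(q-1)^ns$ is not divisible by $q$. ∎

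### 4.3 A Borsuk–Ulam theorem for partial colourings

For a simplicial complex $Y$, let $C_j(Y)$ be the space of oriented chains over $\mathbb K$ spanned by the faces with **$j$ vertices**. Thus $C_0(Y)=\mathbb K$, and $C(Y)$ is the augmented chain complex.

Let $J$ be the complex on $V\times A$ whose faces are the partial maps $V\to A$. Let $K\subseteq J$ consist of the proper partial colourings of $G$. The group $A$ acts on both by translating colours, and it acts freely on nonempty faces.

The complex $J$ is a join of $n$ discrete sets, so $C(J)$ is exact in degrees $0,\dots,n-1$. Orient its faces by the order on $V$. Then $C_n(J)=\mathcal R^{\otimes n}$ is the space of functions on $A^V$. Its cycles are the functions that sum to zero in each coordinate, so they form $\mathcal W$.

For $Q\in Z$, the function $P_GQ$ lies in $\mathcal W$ and vanishes on improper colourings. It is therefore a cycle in $C_n(K)$.

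**Proposition 8.** *Let $A$ act on a finite simplicial complex $Y$ so that no nonempty face is invariant under all of $A$. Let $g:C(K)\to C(Y)$ be an equivariant chain map with $g_0=\mathrm{id}$. Then $g_n(P_GQ)\ne0$ for some $Q\in Z$.*

*Proof.* A bar denotes tensoring with $T$. For $j\ge1$, the module $C_j(Y)$ is a direct sum of modules induced from stabilizers of faces. These stabilizers are proper subgroups, so $\bar C_j(Y)$ is free by Lemma 4. Likewise $\bar C_j(K)$ is free for $j\geq1$. The complex $\bar C(J)$ is exact in degrees below $n$.

By projectivity and exactness, we can successively choose maps $h_j:\bar C_j(Y)\to\bar C_j(J)$, for $0\le j\le n$, with
$$h_0=\mathrm{id},\qquad\partial h_j=h_{j-1}\partial.$$
Let $i:C(K)\to C(J)$ be the inclusion, and put $\varphi_j=\bar i_j-h_j\bar g_j$. These maps commute with $\partial$, and $\varphi_0=0$.

Put $\sigma_0=0$. We next choose maps $\sigma_j:\bar C_j(K)\to\bar C_{j+1}(J)$, for $1\le j\le n-1$, with
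$$\partial\sigma_j=\varphi_j-\sigma_{j-1}\partial.$$
At each step the right side takes values in cycles, by the preceding step. So projectivity and exactness supply $\sigma_j$.

For the same reason, $\rho=\varphi_n-\sigma_{n-1}\partial$ takes values in cycles. It is thus a map $\bar C_n(K)\to\mathcal W\otimes T$.

Suppose $g_n(P_GQ)=0$ for all $Q\in Z$. Since also $\partial(P_GQ)=0$, we get $\rho(P_GQ\otimes t)=P_GQ\otimes t$. Then $\beta$ factors through the free module $\bar C_n(K)$, contrary to Proposition 7. ∎

Let $Y_m$ be the complex on $[m]\times A$ whose faces are the sets containing no full fibre $\{i\}\times A$. It satisfies the hypothesis of Proposition 8, and its faces have at most $m(q-1)$ vertices.

### 4.4 Proof of Theorem A

Let $k=q-1$. A block has only $q-1$ vertices, so it cannot receive all $q$ colours. Hence sending $(v,c)$ to $(i,c)$ for $v\in B_i$ defines an equivariant simplicial map $K\to Y_m$. Let $g$ be the induced chain map.

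We have $C_n(Y_m)=(\Lambda^k\mathcal R)^{\otimes m}$, and $g_n$ is the restriction of the natural projection
$$(\mathcal R^{\otimes k})^{\otimes m}\to(\Lambda^k\mathcal R)^{\otimes m}.$$
By the definition of $F$, this projection sends $f\in\mathcal W=N_{k-1}^{\otimes n}$ to
$$F(f)\,(1\wedge x\wedge\dots\wedge x^{k-1})^{\otimes m}.$$
Proposition 8 therefore gives $Q\in Z$ with $F(P_GQ)\ne0$. Lemma 1 finishes the proof. ∎

### 4.5 Proof of Theorem E

Suppose no such partition exists. A point of $|K|$ is a formal sum $\sum_{c\in A}t_cy_c$, where $t_c\geq0$ and $\sum_ct_c=1$. For $t_c>0$, the point $y_c$ lies in the face spanned by the vertices of colour $c$ in a proper partial colouring. Define
$$\psi_c=\big(t_c,\ t_cf(y_c)\big)\in\mathbb R^{d+1},\qquad w_{i,c}=(\psi_c)_i-\min_{c'}(\psi_{c'})_i,$$
with $\psi_c=0$ when $t_c=0$. These are continuous functions on $|K|$.

Suppose all $w_{i,c}$ vanish at some point. Then every $t_c$ equals $1/q$ and all $f(y_c)$ coincide. Since all degrees are less than $q$, the partial colouring extends greedily to $G$. This gives a partition of the kind we assumed not to exist.

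So we may normalize $w$ to have sum one. For each $i$ some $w_{i,c}$ is zero, so this defines an equivariant map $|K|\to|Y_{d+1}|$.

Take a simplicial approximation on a sufficiently fine barycentric subdivision of $K$. It can be chosen equivariantly: $A$ acts freely, so we choose the image of one vertex in each orbit and translate. Composing with the subdivision chain map gives an equivariant chain map $g:C(K)\to C(Y_{d+1})$ with $g_0=\mathrm{id}$.

But $n>(d+1)(q-1)$, so $C_n(Y_{d+1})=0$. This contradicts Proposition 8. ∎

**Sharpness.** Let $2\le q\le2\Delta$, and write $q=a+b$ with $1\le a,b\le\Delta$. Take $d=1$, and let $f$ be affine with $2q-1$ distinct vertex images. A partition into $q$ sets with intersecting images must consist of the median and $q-1$ left–right pairs. Place $K_{a,b}$ with $a$ vertices on the left and $b$ on the right. The $a$ left vertices have only $q-1-b=a-1$ permitted partners, so no such partition has independent parts.

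## 5. The corollaries

*Proof of Corollary C.* Put $k_0=q(\Delta)-1\ge2\Delta$, and induct on $k\ge k_0$. Pad the blocks to size $k$ with isolated vertices. The case $k=k_0$ is Theorem A.

If $k>k_0$, choose $k_0$ vertices from each block and apply Theorem A to the subgraph they induce. Any one colour class is an independent set meeting every block exactly once. Give it colour $k$, delete it, and apply induction.

Part 1 is immediate. For part 2, Baker, Harman and Pintz [6] proved that $[x-x^{0.525},x]$ contains a prime for all large $x$. Hence the least prime above $2\Delta$ is $2\Delta+O(\Delta^{0.525})$. ∎

Running this proof with that prime in place of $q(\Delta)$ uses only Theorem B. Theorem B and [6] also give the list version: for an absolute constant $C$, the graph $G^+$ is $k$-choosable whenever $k\ge2\Delta+C\Delta^{0.525}$.

*Proof of Corollary D.* For part 1, cut each $V_j$ into $\lfloor|V_j|/k\rfloor$ blocks of size $k$ and at most one smaller block. Then apply Corollary C.

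For the lower bound, take $K_{\Delta,\Delta}$ with sides $V_1,V_2$. If $k\le\Delta$, every colour must occur on both sides, which is impossible. If $\Delta<k<2\Delta$, all $2\Delta$ vertices must receive different colours, which is also impossible.

For part 2 we use the reduction in [7, 19]. List the vertices by nonincreasing weight $w$. Append isolated vertices of weight zero until $k$ divides their number, and cut the list into consecutive blocks $B_1,\dots,B_m$ of size $k$. Apply Corollary C.

Let $\{u_1,\dots,u_m\}$ and $\{v_1,\dots,v_m\}$ be two colour classes, with $u_i,v_i\in B_i$. Then $w(u_{i+1})\le w(v_i)$ for each $i<m$, so
$$\sum_{i\ge2}w(u_i)\le\sum_{i\ge1}w(v_i).$$
After the added vertices are deleted, this is the EQ1 condition. ∎
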